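\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Dimension-free maximal inequalities]{Dimension-free maximal inequalities for the inverse Gauss measure and all log-convex densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maximal operators, inverse Gauss measure, dimension-free estimates}
\subjclass[2020]{42B25, 60H30}

\begin{document}

\begin{abstract}
We prove that, for every convex function $V$ on $\Rn$, the centered Hardy-Littlewood maximal operator of the measure $e^Vdx$ is of weak type $(1,1)$ with a constant that depends neither on $n$ nor on $V$. This covers the inverse Gauss measure and measures of arbitrarily fast volume growth. In a natural class of product measures, convexity is also necessary.
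\end{abstract}

\maketitle

\section{Introduction}

Let $V:\Rn\to\mathbb R$ be continuous and let $\mu_V$ be the measure with density $e^V$. Its \textit{centered Hardy-Littlewood maximal operator} is
$$
\CM_Vf(x):=\sup_{r>0}\frac1{\mu_V(B(x,r))}\int_{B(x,r)}|f|\,d\mu_V,\quad x\in\Rn,
$$
where the balls are Euclidean. We denote by $\mathfrak c(V)$ the norm of $\CM_V$ from $L^1(\mu_V)$ into $L^{1,\infty}(\mu_V)$. Besicovitch's covering theorem gives $\mathfrak c(V)\le C^n$.

Up to normalization, $V(x)=|x|^2$ gives the \textit{inverse Gauss measure}, a model for spaces of superexponential volume growth. Betancor, Castro and De Le\'on-Contreras (\cite{BCD}) characterized the Hardy-Littlewood property of a Banach lattice by the weak type $(1,1)$ of the lattice version of this maximal operator. Their argument freezes the density on small balls, and its constants depend on $n$. We ask whether there is a maximal theorem that is insensitive both to the dimension and to the rate of growth.

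For $V=0$, Stein proved dimension-free $L^p$ bounds, $p>1$. Stein and Str\"omberg (\cite{StSt}) showed that $\mathfrak c(0)=O(n)$ and asked whether $\mathfrak c(0)$ is bounded. Spector and Stockdale (\cite{SpSt}) recently obtained $O(\sqrt n\log n)$; see also \cite{Inf} for the relation of this question to differentiation in infinite dimensions. For the Gauss measure the constants grow exponentially with $n$, in the weak type inequality (\cite{Al}) and in every $L^p$, $1<p<\infty$ (\cite{CrSj}). Dimension-free $L^p$ bounds are known for some doubling radial measures (\cite{CrSo}). For radially increasing densities, Infante proved a dimension-free weak type inequality restricted to \emph{radial} functions; see the survey \cite{AP}.

Our main result is the following.

\begin{Th}\label{Th:main}
There is an absolute constant $C$ such that, for every $n\ge1$ and every convex $V:\Rn\to\mathbb R$, the following assertions hold.
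\begin{itemize}
\item[$(a)$] $\mathfrak c(V)\le C$.
\item[$(b)$] $\|\CM_Vf\|_{L^p(\mu_V)}\le \frac{Cp}{p-1}\|f\|_{L^p(\mu_V)}$, for $1<p<\infty$.
\item[$(c)$] If $X$ is an $L^q$ space, $1<q<\infty$, then $\CM_V$, acting in the variable $x$, is bounded from $L^1_X(\mu_V)$ into $L^{1,\infty}_X(\mu_V)$ with a constant depending only on $q$.
\end{itemize}
\end{Th}

No symmetry, smoothness or growth condition is imposed on $V$. As far as we know, even $(b)$ is new for the inverse Gauss measure. The case $V=0$ of $(a)$ is the inequality asked for in \cite{StSt}. We prove it along the way, but claim no priority for that case: our concern is the uniform estimate for nondoubling measures. We do not know whether $(c)$ extends to every lattice with the Hardy-Littlewood property.

The next result shows that convexity is the natural hypothesis.

\begin{Th}\label{Th:prod}
Let $\phi\in C^2(\mathbb R)$ have bounded second derivative, and put $V_{n,\lambda}(x):=\lambda\sum_{i=1}^n\phi(x_i)$. The following assertions are equivalent.
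\begin{itemize}
\item[$(a)$] $\phi$ is convex.
\item[$(b)$] $\sup_{n\ge1,\,\lambda>0}\mathfrak c(V_{n,\lambda})<\infty$.
\item[$(c)$] For every $\lambda>0$, $\liminf_{n\to\infty}\mathfrak c(V_{n,\lambda})^{1/n}=1$.
\end{itemize}
\end{Th}

As in \cite{BCD}, we follow Muckenhoupt (\cite{Mu}) and split $\CM_V$ into local and global parts. Our local region has to be so large that the density cannot be frozen on it. We treat it by an energy estimate for a damped wave equation, combined with the following Euclidean trace inequality. The operators $\nabla$, $\dv$ and $\Delta$ act on $x$.

\begin{Th}\label{Th:trace}
Let $v:\Rn\times[0,T]\to[0,1]$ be Lipschitz with compact support. Suppose that $\partial_tv=\dv J+\nu$ in $\Rn\times(0,T)$, with $J\in L^2$ and $\nu\in L^1$. Let $E(v)$ be the set of those $x$ for which there is $t\in(0,T)$ such that
\begin{equation}\label{half}
\max\{v(x+\eta,t),v(x-\eta,t)\}>1/2\quad\text{for all }|\eta|\le\sqrt t.
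\end{equation}
Then, with an absolute constant $C$,
$$
|E(v)|\le C\mathcal N(v),\qquad \mathcal N(v):=\|v(\cdot,0)\|_1+\|\nabla v\|_2^2+\|J\|_2^2+\|\nu\|_1.
$$
\end{Th}

The quantity $\mathcal N(v)$ is of the kind used to define parabolic capacity (\cite{Pi}). To prove Theorem \ref{Th:trace} we perturb the drift of a conditioned Brownian motion (F\"ollmer's drift) in its own direction. This device is due to Eldan and Lee (\cite{EL}) and was refined by Lehec (\cite{Le}). Here it is used repeatedly, with independent random signs.

We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$ with $C$ \emph{absolute}, unless otherwise indicated. By $W_t$ we denote both the semigroup $e^{t\Delta/2}$ and its kernel.

\section{Proof of Theorem \ref{Th:trace}}

The set $E(v)$ is open, so it suffices to bound $|K|$ for a compact $K\subset E(v)$ with $|K|>0$. By compactness there is a Borel map $t:K\to(0,T)$, with finitely many values, such that \eqref{half} holds at $(x,t(x))$. We shall displace the graph of this map at random, so as to obtain a measure with parabolic energy $O(|K|)$.

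\subsection{A random displacement}

Fix powers of two $S>2T$ and $s_0<\min_K t$. Put $K_I:=\{x\in K:t(x)\in I\}$. Let $\mathcal D$ be the tree of dyadic intervals $I\subset[0,S/2)$ with $|I|\ge s_0$ and $|K_I|>0$. We use a time $u\in[0,u_*]$, $u_*:=S-s_0$, and always write $s:=S-u$. An interval $I\in\mathcal D$ is \textit{alive} when $|I|<s\le2|I|$; those of length $s_0$ are also alive at $u_*$. Thus $I$ lives for a time $|I|$ and is then replaced by its children, at a \textit{splitting time}.

Under a probability $\QQ$, with expectation $\EE$, take three independent objects: a uniform point $\mathbf x\in K$, a standard Brownian motion $\mathsf w$ in $\Rn$, and independent symmetric signs $(\varepsilon_b)_{b\ge0}$. Let $X_u:=\mathbf x+\mathsf w_s$, and let $I_u$ be the alive interval containing $t(\mathbf x)$. The $\sigma$-algebra $\CF_u$ is generated by all the signs and by $(X,I)$ up to time $u$.

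Let $\PP$ be the $\sigma$-finite measure under which $X$ is a Brownian motion with Lebesgue initial distribution, $I$ passes to a uniformly chosen child in $\mathcal D$ at each splitting time, and $X$, $I$ and the signs are independent. Let $\pi(I)$ be the probability that this descent visits $I$. By reversibility of Brownian motion,
$$
\frac{d\QQ}{d\PP}\Big|_{\CF_u}=\frac{M_u}{|K|\pi(I_u)},\qquad M_u:=W_s\chi_{K_{I_u}}(X_u)\in(0,1].
$$
Hence $dX=\xi\,du+dB$, where $\xi_u:=\nabla\log W_s\chi_{K_{I_u}}(X_u)$ and $B$ is an $(\CF_u)$-Brownian motion under $\QQ$. H\"older's inequality, applied to each directional derivative, gives
\begin{equation}\label{grad}
|\nabla W_sg|\lesssim s^{-1/2}(W_sg)^{7/8},\quad 0\le g\le1.
\end{equation}
Setting $f:=M^{1/4}$, we get $f|\xi|\lesssim s^{-1/2}$ and $f|\xi|^2\lesssim s^{-1}$.

Let $\alpha$ and $\kappa\le\alpha^2$ be small positive numbers, and let $\sigma_0$ be the first time at which $0\notin I_u$. We introduce the bounded clock and the stopping times
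$$
\theta_u:=\kappa\int_{\sigma_0}^{u\vee\sigma_0}f|\xi|^2,\qquad \sigma_z:=\inf\{u:\theta_u\ge z\}\wedge u_*,\quad z>0.
$$
With $\beta(z):=(1-|z-1|)_+$, define
$$
G(z):=\alpha\sum_{b\ge0}\varepsilon_b\beta(z-b),\qquad e_u:=\kappa G'(\theta_u)f_u\xi_u\chi_{\{u\ge\sigma_0\}},\qquad X'_u:=X_u+\int_0^ue,
$$
where $G'$ is the right derivative. Then $|G|\le\alpha$, $|G'|\le 1$,
\begin{equation}\label{e}
\int_0^ue\cdot\xi=G(\theta_u)\quad\text{and}\quad |e|^2du\le\kappa f\,d\theta .
\end{equation}
For $u\ge\sigma_0$ we have $s\le2t(\mathbf x)$. Since $|e|\lesssim\kappa s^{-1/2}$, for small $\kappa$ we get
\begin{equation}\label{eta}
|\eta|\le\sqrt{t(\mathbf x)},\qquad \eta:=X'_{u_*}-X_{u_*}.
\end{equation}
Reversing all the signs changes $\eta$ into $-\eta$.

Since $e$ is bounded, Girsanov's theorem applies to
$$
\PP':=\exp\Big(-\int_0^{u_*}e\cdot dX-\frac12\int_0^{u_*}|e|^2\Big)\PP .
$$
Under $\PP'$ the pair $(X',I)$ evolves, relative to $(\CF_u)$, as $(X,I)$ does under $\PP$. So the $\QQ$-law of $(X',I)$ is equivalent to the $\PP$-law of $(X,I)$. We write its density on $[0,u]$, evaluated at $(X',I)$, as $N_u/(|K|\pi(I_u))$. By martingale representation, $dN=N\tilde\xi\cdot dX'$ between splitting times. Both $N$ and $\tilde\xi$ are nonanticipating functions of $(X',I)$ alone, since the signs have been averaged out. Note that $N=M$ on $[0,\sigma_0]$.

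\begin{Lem}\label{Lem:signs}
The absolute constants $\alpha$ and $\kappa$ can be chosen so that
$$
\EE\int_0^{u_*}N^{1/2}|\xi|^2du\lesssim1\quad\text{and}\quad \QQ\Big(\sup_u N_u/M_u>z\Big)\lesssim z^{-1/2},\quad z>0.
$$
\end{Lem}

The idea is that each sign can be partly recognized from the path $(X',I)$. Averaging over it must therefore lower the density.

\begin{proof}
\textbf{Step 1: It\^o's formula.}
Put $Y:=e^{-G(\theta)}N/M$ and $\delta:=\tilde\xi-\xi$. By \eqref{e}, the probability $\widetilde\QQ:=N_{u_*}(|K|\pi(I_{u_*}))^{-1}\PP'$ has density process
$$
\Lambda_u=Y_u\exp\Big(-\int_0^ue\cdot dB-\frac12\int_0^u|e|^2\Big)
$$
with respect to $\QQ$. Between splitting times,
$$
dY=Y\delta\cdot(dB+e\,du),\qquad d\Lambda=\Lambda(\delta-e)\cdot dB.
$$
So the drift of $\sqrt Y$ is $\sqrt Y(\frac12\delta\cdot e-\frac18|\delta|^2)\le\sqrt Y(|e|^2-\frac1{16}|\delta|^2)$. At a splitting time, $Y/Y_-=\Lambda/\Lambda_-$ has conditional mean one. Hence $\sqrt{Y/Y_-}-1$ and $-\frac12(\sqrt{Y/Y_-}-1)^2$ have the same conditional mean. Define
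$$
H_u:=\int_0^u|\delta|^2+\sum_{u'\le u}\big(\sqrt{Y_{u'}/Y_{u'-}}-1\big)^2,\qquad \CA:=\EE\int_0^{u_*}\sqrt Yf\,d\theta .
$$
By \eqref{e}, $e^{-\theta}\sqrt Y$ is a supermartingale; in particular $\CA<\infty$. Localization and Fatou's lemma give, for every stopping time $\tau\le u_*$,
\begin{equation}\label{ito}
\EE\sqrt{Y_\tau}+\frac1{16}\EE\int_0^\tau\sqrt{Y_-}\,dH\le1+\kappa\CA .
\end{equation}

\textbf{Step 2: recognizing one sign.}
Fix an integer $b\ge0$. Write $\sigma:=\sigma_b$, $\lambda_u:=\Lambda_u/\Lambda_\sigma$, $\gamma:=\beta-\frac12\beta(\cdot-2)$, and
$$
\CA_b:=\EE\int_\sigma^{\sigma_{b+5}}\sqrt Yf\,d\theta,\qquad \mathcal H_b:=\EE\int_{(\sigma,\sigma_{b+5}]}\sqrt{Y_-}\,(dH+|e|^2du).
$$
We claim that
\begin{equation}\label{block}
\alpha\Big|\EE\int_\sigma^{\sigma_{b+5}}\sqrt Y\gamma(\theta-b)f\,d\theta\Big|\lesssim\alpha^2\CA_b+\alpha^{-4}\mathcal H_b.
\end{equation}

Let $\tau$ be the minimum of $\sigma_{b+5}$ and the first $u\ge\sigma$ at which one of
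$$
|\log\lambda_u|,\qquad\Big|\int_\sigma^ue\cdot dB\Big|,\qquad\Big(\int_\sigma^u|\delta|^2\Big)^{1/2}
$$
is at least $\alpha^2$. Let $\mathcal B$ be the event that one of them is at least $\alpha^2$ at $u=\tau$. We have $Y_\tau\lesssim\lambda_\tau Y_\sigma$, and $Y=(1+O(\alpha^2))Y_\sigma$ on $[\sigma,\tau)$. Since $\lambda$ is a martingale, It\^o's formula gives
$$
\EE[(\sqrt{\lambda_\tau}-1)^2|\CF_\sigma]=2-2\EE[\sqrt{\lambda_\tau}|\CF_\sigma]\lesssim\EE\Big[\int_{(\sigma,\tau]}(dH+|e|^2du)\Big|\CF_\sigma\Big].
$$
Moreover,
$$
\alpha^4(1+\lambda_\tau)\chi_{\mathcal B}\lesssim(\sqrt{\lambda_\tau}-1)^2+\Big|\int_\sigma^\tau e\cdot dB\Big|^2+\int_\sigma^\tau|\delta|^2.
$$
Therefore
\begin{equation}\label{bad}
\EE\big[\sqrt{Y_\sigma}(1+\lambda_\tau)\chi_{\mathcal B}\big]\lesssim\alpha^{-4}\mathcal H_b.
\end{equation}

Let $\omega(z):=1-\int_0^z\beta(z'-2)\,dz'$. This function equals $1$ for $z\le2$, vanishes for $z\ge4$, and has a Lipschitz derivative. For $u\ge\sigma$ put
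$$
\tilde f_u:=\Big(\frac{N_u}{Y_\sigma}\Big)^{1/4},\qquad\tilde\theta_u:=\kappa\int_\sigma^u\tilde f|\tilde\xi|^2,\qquad\Psi:=\int_\sigma^{u_*}\omega(\tilde\theta)(\tilde f\wedge2)\,d\tilde\theta\in[0,8].
$$
Under $\widetilde\QQ$, the conditional law of $(X',I)$ given $\CF_\sigma$ is determined by $\sigma$ and the path $(X',I)|_{[0,\sigma]}$. Thus $\EE[\lambda_{u_*}\Psi|\CF_\sigma]$ is a function of $\sigma$, $Y_\sigma$ and that path. None of these changes when $\varepsilon_b$ is reversed. Hence
\begin{equation}\label{zero}
\EE\big[\varepsilon_b\sqrt{Y_\sigma}\,\lambda_{u_*}\Psi\big]=0.
\end{equation}

We now compute $\Psi$ outside $\mathcal B$, assuming $\sigma<u_*$ (otherwise all the integrals vanish). On $[\sigma,\tau]$ we have $\tilde f=(1+\frac14G(\theta)+O(\alpha^2))f\le2$. Since $\big||\tilde\xi|^2-|\xi|^2\big|\le\alpha^2|\xi|^2+2\alpha^{-2}|\delta|^2$,
\begin{align*}
d\tilde\theta&=\big(1+\tfrac14G(\theta)+O(\alpha^2)\big)d\theta+O(\alpha^{-2}|\delta|^2)\,du,\\
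\tilde\theta&=\theta-b+\tfrac14\textstyle\int_b^\theta G+O(\alpha^2).
\end{align*}
In particular either $\tau=u_*$ or $\tilde\theta_\tau\ge4$, so $\Psi\chi_{\mathcal B^c}$ is $\CF_\tau$-measurable. By Taylor's formula, outside $\mathcal B$,
\begin{equation}\label{taylor}
\lambda_\tau\Psi=\Psi^0+O\Big(\alpha^2\int_\sigma^\tau f\,d\theta+\alpha^{-2}\int_\sigma^\tau|\delta|^2\Big),
\end{equation}
where
$$
\Psi^0:=\int_\sigma^{\sigma_{b+5}}\Big[\omega(\theta-b)\Big(1+\frac{G(\theta)}2\Big)+\frac{\omega'(\theta-b)}4\int_b^\theta G\Big]f\,d\theta=O(1).
$$
Conditioning on $\CF_\tau$ in \eqref{zero}, and using \eqref{bad} and \eqref{taylor}, we get
$$
\big|\EE[\varepsilon_b\sqrt{Y_\sigma}\Psi^0]\big|\lesssim\alpha^2\CA_b+\alpha^{-4}\mathcal H_b.
$$
Neither $Y_\sigma$, $\theta$ nor $f$ depends on $\varepsilon_b$, and $\Psi^0$ is affine in $\varepsilon_b$. Since $\omega\beta=\beta$ and $\omega'(z)\int_0^z\beta=-\beta(z-2)$,
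$$
\EE[\varepsilon_b\sqrt{Y_\sigma}\Psi^0]=\frac\alpha2\,\EE\int_\sigma^{\sigma_{b+5}}\sqrt{Y_\sigma}\,\gamma(\theta-b)f\,d\theta .
$$
It remains to replace $Y_\sigma$ by $Y$ in the last integral. On $[\sigma,\tau)$ the error is $O(\alpha^2\CA_b)$. The rest of the interval is nonempty only on $\mathcal B$, and the supermartingale property gives $\EE[\int_\tau^{\sigma_{b+5}}\sqrt Y\,d\theta\,|\CF_\tau]\lesssim\sqrt{Y_\tau}$. By \eqref{bad}, this error is $O(\alpha^{-4}\mathcal H_b)$. Thus \eqref{block} holds.

\textbf{Step 3: summation.}
For $z\ge0$ we have $\sum_{b\ge0}\gamma(z-b)\ge\frac12(z\wedge1)$. Also $\EE\int_0^{\sigma_1}\sqrt Y\,d\theta\lesssim1$. Summing \eqref{block} and using \eqref{e} and \eqref{ito}, we obtain
$$
\CA\lesssim1+\alpha\CA+\alpha^{-5}(1+\kappa\CA).
$$
Choosing first $\alpha$ and then $\kappa$ small gives $\CA\lesssim1$. The second assertion of the lemma now follows from \eqref{ito}, and $\EE\int_{\sigma_0}^{u_*}N^{1/2}|\xi|^2\lesssim\CA/\kappa$.

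Finally, let $m:=W_s\chi_{K_I}$, where $I$ is the alive interval containing $0$, and $m:=0$ if there is none. Between splitting times, $\frac d{du}\int m^{3/2}=\frac38\int m^{-1/2}|\nabla m|^2$. The function $\int m^{3/2}$ vanishes at $u_*$, and its downward jumps add up to at most $\frac32|K|$. Hence
$$
|K|\,\EE\int_0^{\sigma_0}N^{1/2}|\xi|^2du=\iint m^{-1/2}|\nabla m|^2dx\,du\le4|K|.\qedhere
$$
\end{proof}

\subsection{The energy of the displaced graph}

Let $\zeta$ be the first time at which $N>C_1M$, with $\zeta=\infty$ if there is none. We fix the absolute constant $C_1\geq 1$ so that $\QQ(\zeta<\infty)\le1/10$. For $I$ alive at time $u$, define
\begin{align*}
m_I(x,u)&:=|K|\,\EE[W_{s/2}(x-X'_u);\,I_u=I,\,u<\zeta],\\
j_I(x,u)&:=|K|\,\EE[W_{s/2}(x-X'_u)(\xi_u+e_u);\,I_u=I,\,u<\zeta],
\end{align*}
and let $\rho(x,t):=s_0^{-1}\sum_{|I|=s_0}m_I(x,u_*)\chi_I(t)$. Its backward potential and its energy are
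$$
\CG\rho(\cdot,t):=\int_t^\infty W_{t'-t}\rho(\cdot,t')\,dt',\qquad\CE(\rho):=\iint\rho\,\CG\rho\,dx\,dt<\infty.
$$
Since $(-\partial_t-\frac12\Delta)\CG\rho=\rho$, the energy identity for the heat equation gives
\begin{equation}\label{heat}
\sup_t\|\CG\rho(\cdot,t)\|_2^2\le2\CE(\rho),\qquad\|\nabla\CG\rho\|_2^2\le2\CE(\rho).
\end{equation}
The same holds for the forward potential $\CG^*\rho$.

\begin{Lem}\label{Lem:energy}
$\CE(\rho)\lesssim|K|$.
\end{Lem}

\begin{proof}
\textbf{Step 1: estimates for $m_I$.}
By the definition of $N$,
$$
|K|\,\EE[W_{s/2}(x-X'_u)N_u^{-1};\,I_u=I]=1.
$$
Before $\zeta$ we have $N\le C_1$ and $|\xi+e|\le2|\xi|\lesssim s^{-1/2}N^{-1}$. So $m_I$ is the image under $W_{s/2}$ of a density bounded by $C_1$, and $|\nabla m_I|+|j_I|\lesssim s^{-1/2}$. H\"older's inequality gives
$$
|j_I|^2\le4m_I^{1/2}|K|\,\EE[W_{s/2}(x-X'_u)N_u^{1/2}|\xi_u|^2;\,I_u=I].
$$
By Lemma \ref{Lem:signs}, $\sum_I\iint m_I^{-1/2}|j_I|^2\,dx\,du\lesssim|K|$. Here and below, $u$ runs over the life of $I$.

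It\^o's formula gives $\partial_um_I\le\frac14\Delta m_I-\dv j_I$, the defect being the mass removed at time $\zeta$. If $m$ is a sum of alive $m_I$'s, $j$ is the corresponding sum, and $\Gamma$ is convex and nondecreasing with $\Gamma(0)=0$, it follows that
\begin{equation}\label{Gamma}
\frac d{du}\int\Gamma(m)\,dx\le\int\Gamma''(m)\Big(2|j|^2-\frac18|\nabla m|^2\Big)dx.
\end{equation}
At a splitting time, the children's functions add up to at most $m_I$. So $\sum_I\int m_I^{3/2}$ has no upward jumps, and \eqref{Gamma} yields
\begin{equation}\label{dI}
\sum_I\int d_I\,dx\lesssim|K|,\qquad d_I:=\int m_I^{-1/2}(|\nabla m_I|^2+|j_I|^2)\,du.
\end{equation}
Put $a_I:=|I|^{-1/2}\int(|\nabla m_I|+|j_I|)\,du$ and $\bar m_I:=|I|^{-1}\int m_I\,du$. Then $a_I\lesssim1$ and $a_I^2\lesssim\bar m_I^{1/2}d_I\lesssim d_I$.

\textbf{Step 2: almost orthogonality.}
We claim that
\begin{equation}\label{orth}
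\Big\|\sum_I|I|^{-1/2}a_I(x)\chi_I(t)\Big\|_{L^2(dx\,dt)}^2\lesssim|K|.
\end{equation}
Let $\mathcal D_k(I)$ be the set of descendants of $I$ of generation $k$, and $\Sigma_{I,k}:=\sum_{I'\in\mathcal D_k(I)}\bar m_{I'}$. Take $\Gamma=0$ on $[0,C_1]$, with $\Gamma''(z)=z^{-1/2}\chi_{\{z>C_1\}}$. We apply \eqref{Gamma} to the sum $m$ over the alive subintervals of $I$, from the birth of $I$, when $\Gamma(m)=0$, through generation $k$. In this period, $m^{-1/2}|j|^2\le2^{k/2}\sum m_{I'}^{-1/2}|j_{I'}|^2$. Jensen's inequality and \eqref{dI} then give
$$
\sum_I\int\Gamma(\Sigma_{I,k})\lesssim(k+1)2^{k/2}|K|.
$$
Since $z^{1/2}\lesssim1+\Gamma(z)^{1/3}$ and $a_I^3\lesssim d_I$, H\"older's inequality shows that $\sum_I\int a_I^2\Sigma_{I,k}^{1/2}\lesssim(k+1)^{1/3}2^{k/6}|K|$. Also,
$$
\sum_{I'\in\mathcal D_k(I)}a_{I'}\lesssim2^{k/4}\Sigma_{I,k}^{1/4}\Big(\sum_{I'\in\mathcal D_k(I)}d_{I'}\Big)^{1/2}.
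$$
Hence the left side of \eqref{orth} is at most
$$
2\sum_{k\ge0}2^{-k/2}\sum_I\sum_{I'\in\mathcal D_k(I)}\int a_Ia_{I'}\lesssim\sum_{k\ge0}2^{-k/4}(k+1)^{1/6}2^{k/12}|K|\lesssim|K|.
$$

\textbf{Step 3: duality.}
Let $\varphi:=\CG\rho+\CG^*\rho\ge0$ and $g:=|\nabla\CG\rho|+|\nabla\CG^*\rho|$. Denote by $\varphi_I$ and $g_I$ their means over $t\in I$. Let $\hat I$ be the parent of $I$, with $\hat I=I$ for the root. Since $\partial_t\varphi=\frac12\Delta(\CG^*\rho-\CG\rho)$, the function $\varphi_I-\varphi_{\hat I}$ is the divergence of a field of size $O(|I|g_{\hat I})$.

Let $\varphi_{I,u}$ move linearly from $\varphi_{\hat I}$ to $\varphi_I$ during the life of $I$, and put $\Xi(u):=\sum_{I\text{ alive}}\int\varphi_{I,u}m_I\,dx$. This function has no upward jumps, and
$$
\Xi'(u)\le C\sum_{I\text{ alive}}\int g_{\hat I}(|\nabla m_I|+|j_I|)\,dx.
$$
Moreover $\Xi(u_*)=2\CE(\rho)$, and $\Xi(0)\lesssim(\CE(\rho)|K|)^{1/2}$ by \eqref{heat}. For $t\in I$, $g_{\hat I}(x)$ is bounded by the dyadic maximal function of $g(x,\cdot)$ at $t$. So \eqref{orth} and \eqref{heat} give
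$$
\CE(\rho)\lesssim(\CE(\rho)|K|)^{1/2}+\sum_I|I|^{1/2}\int g_{\hat I}a_I\,dx\lesssim(\CE(\rho)|K|)^{1/2}.\qedhere
$$
\end{proof}

\subsection{End of the proof}

The function $\rho/|K|$ is the density, on the event $\{\zeta=\infty\}$, of a random point close to $(\mathbf x+\eta,t(\mathbf x))$. The difference is a Gaussian vector of covariance $\frac32s_0\,\mathrm{Id}$ in space, and at most $s_0$ in time. By \eqref{half}, \eqref{eta} and the symmetry of $\eta$, we have $v(\mathbf x+\eta,t(\mathbf x))>1/2$ with probability at least $1/2$. Since $v$ is uniformly continuous, for $s_0$ small the function $\rho':=\rho\chi_{\{t<T,\,v>1/4\}}$ has integral at least $|K|/3$. Also $\CE(\rho')\le\CE(\rho)\lesssim|K|$.

Let $\psi:=\CG\rho'$ and $w:=1-e^{-\psi}$. Then $0\le w\le1$, $w(\cdot,T)=0$ and $(-\partial_t-\frac12\Delta)w\ge e^{-\psi}\rho'$. By \eqref{heat}, $\|\nabla w\|_2^2\lesssim|K|$. Jensen's inequality gives $\iint e^{-\psi}\rho'\gtrsim|K|$. Multiplying by $v$ and integrating by parts, we obtain
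\begin{align*}
|K|&\lesssim\int v(x,0)w(x,0)\,dx+\iint\Big(w\nu-J\cdot\nabla w+\frac12\nabla v\cdot\nabla w\Big)\\
&\lesssim\mathcal N(v)+(\mathcal N(v)|K|)^{1/2}.
\end{align*}
Thus $|K|\lesssim\mathcal N(v)$. \qed

\section{Proof of Theorem \ref{Th:main}}

By Besicovitch's theorem we may assume that $n$ exceeds a large absolute constant. We first record that, for $V$ convex,
\begin{equation}\label{cap}
\mu_V(B(x,r))\gtrsim|B(x,r)|\exp\Big(V(z)-\frac{2n|z-x|^2}{r^2}\Big),\quad|z-x|\le r/2.
\end{equation}
Indeed, $V\ge V(z)$ on a half-space whose boundary contains $z$. A coordinate of a uniform point of the unit ball has density comparable to $\sqrt n(1-y^2)^{(n-1)/2}$, which is at least $\sqrt ne^{-ny^2}$ for $|y|\le3/4$. Integrating over $[d,d+n^{-1/2}]$, with $d=|z-x|/r$, gives \eqref{cap}.

\subsection{The local estimate}

\begin{Prop}\label{Prop:loc}
Let $V$ be convex and $L$-Lipschitz, $L>0$. For every $0\le F\in L^1(\Rn,dx)$,
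$$
\mu_V\Big(\Big\{x:\int_{B(x,r)}F>\mu_V(B(x,r))\text{ for some }r\le\frac n{2L}\Big\}\Big)\lesssim A:=\int F.
$$
\end{Prop}

By approximation in $L^1$ and Fatou's lemma, we may assume that $F$ is the sum of a nonnegative $C_c^\infty$ function and a positive multiple of $\exp(-\sqrt{1+|x|^2})$. The notation of Section 2 is no longer in force. Fix $\epsilon:=10^{-9}$, $m:=10^9$ and $N:=n+2m$. For $0<r\le n/L$ put
$$
U(\cdot,r):=k_r*F,\qquad k_r(x):=\binom{N/2}m\frac{(1-|x|^2/r^2)_+^m}{|B(0,r)|},
$$
and $U(\cdot,0):=F$. The kernel $k_r$ is the projection on $\Rn$ of the uniform probability on the sphere of radius $r$ in $\mathbb R^{N+2}$. So $U$ solves Darboux's equation $U_{rr}+\frac{N+1}rU_r=\Delta U$. We use the variables $t:=r^2/N$ and $\tau:=N\log r$, a dot for $\partial_\tau$, and $D:=\frac rN\nabla$. The equation becomes
\begin{equation}\label{wave}
\ddot U+\dot U=D\cdot DU.
\end{equation}

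Let $p:=\dot U/U$ and $q:=DU/U$. Up to a constant factor, $r^NU$ equals $\int(r^2-|x-y|^2)_+^mF(y)\,dy$. Hence $|\nabla(r^NU)|\le\partial_r(r^NU)$, and $(r^NU)^{1/m}$ is convex in $\tau$ by Minkowski's inequality. That is,
\begin{equation}\label{cone}
|q|\le1+p,\qquad\dot p\ge-(1+p)^2/m.
\end{equation}
Moreover, $1+p$ is the mean of $\frac{2m}N(1-|x-y|^2/r^2)^{-1}$ with respect to $k_r(x-y)F(y)\,dy/U$. By Jensen's inequality,
\begin{equation}\label{cube}
\int U(1+p)^3dx\le\Big(\frac{2m}N\Big)^3\binom{N/2}m\binom{N/2-3}{m-3}^{-1}A\le2A.
\end{equation}

We compare $\log U$ with the Hopf-Lax evolution of $V$,
$$
h(x,t):=\sup_{y\in\Rn}\big\{V(x+y)-8|y|^2/t\big\},\qquad h(\cdot,0):=V.
$$
This function is convex and $L$-Lipschitz in $x$, Lipschitz in $t$, and satisfies $\partial_th=|\nabla h|^2/32$ almost everywhere. Thus $a:=\dot h$ and $b:=Dh$ satisfy $|b|^2=16a\le1$. Finally, put
$$
R:=\log U-h,\qquad\psi(z):=\frac1{\cosh(\epsilon z)},\qquad\Omega:=U\psi(R),\qquad\langle g\rangle:=\iint g\,\Omega\,dx\,d\tau,
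$$
where the integral is over $0<r\le n/L$.

\begin{Lem}\label{Lem:wave}
$\langle p^2+|q|^2+a\rangle\lesssim A$.
\end{Lem}

\begin{proof}
With constants depending on $F$, $L$ and $n$, the function $U$ decays exponentially, the derivatives of $\log U$ are bounded, and $p,q,a,b$ are $O(r)$. This justifies the integrations by parts below and shows that all the brackets are finite. Let $\sigma:=\psi'(R)/\psi(R)$, so that $|\sigma|\le\epsilon$ and
$$
\dot\Omega=\Omega((1+\sigma)p-\sigma a),\qquad D\Omega=\Omega((1+\sigma)q-\sigma b).
$$

\textbf{Step 1.} The function $\varphi(z):=\psi(z)+\int_{-\infty}^z\psi$ is bounded. By \eqref{wave},
\begin{multline*}
\frac d{d\tau}\int\big[(U+\dot U)\varphi(R)-\Omega\big]dx\\
=\int\Omega\big[(1+\sigma)\big(p^2-|q|^2-(1+p)a+q\cdot b\big)+\sigma a\big]dx.
\end{multline*}
The integral being differentiated is $O(A)$, because $U+\dot U$ is nonnegative and has integral $A$. Since $h$ is convex, $\int D\Omega\cdot b\le0$, and therefore $\int\Omega(1+\sigma)q\cdot b\le16\epsilon\int\Omega a$. Using also $pa\ge-(a+p^2)/2$, we obtain
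\begin{equation}\label{one}
\langle|q|^2+a\rangle\le5\langle p^2\rangle+CA.
\end{equation}

\textbf{Step 2.} Equation \eqref{wave} implies
$$
\tfrac12\partial_\tau(\dot U^2+|DU|^2)=-\dot U^2+D\cdot(\dot U\,DU)+|DU|^2/N.
$$
Multiplying by $\psi(R)/U$ and integrating, we get
\begin{multline*}
\frac d{d\tau}\int\frac\Omega2(p^2+|q|^2)\,dx=\int\Omega\Big[-p^2+\frac{|q|^2}N+\frac{1-\sigma}2p(|q|^2-p^2)\\
+\sigma p\,q\cdot b-\frac{\sigma a}2(p^2+|q|^2)\Big]dx.
\end{multline*}
The integral being differentiated is nonnegative and tends to $0$ as $r\to0$. Since $p\ge-1$, it follows that
\begin{equation}\label{two}
\langle p^2\rangle\le3\langle p_+|q|^2\rangle+6\epsilon\langle|q|^2\rangle.
\end{equation}

\textbf{Step 3.} By \eqref{cone},
$$
\partial_\tau(\Omega p_+^3)\ge\Omega\big[(1-\epsilon)p_+^4-\epsilon p_+^3-3\epsilon p_+^2(1+p)^2\big]\ge\Omega\big[(1-8\epsilon)p_+^4-7\epsilon p^2\big].
$$
Together with \eqref{cube}, this gives $\langle p_+^4\rangle\le8\epsilon\langle p^2\rangle+CA$. Separating the cases $p\le10^{-2}$ and $p>10^{-2}$, we also deduce from \eqref{cone} that $p_+|q|^2\le10^{-2}|q|^2+4\cdot10^6p_+^4$. Inserting these two bounds and \eqref{one} in \eqref{two} gives $\langle p^2\rangle\le\frac12\langle p^2\rangle+CA$. The lemma now follows from \eqref{one}.
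\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:loc}]
Let $Z:=U/\cosh R\le\Omega\le U$. Take a smooth nondecreasing $\vartheta$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $j\in\mathbb Z$ define
$$
v_j:=\vartheta(\log Z-j)=:\Psi_j(\log U,h).
$$
As a function of $(x,t)$, $v_j$ is Lipschitz with compact support. The first and second derivatives of $\Psi_j$, evaluated at $(\log U,h)$, are $O(\chi_j)$, where $\chi_j$ is the characteristic function of $\{e^{j-1}\le Z\le e^j\}$. Put $P_j:=(p^2+|q|^2+a)\chi_j$ and $g:=p\,\partial_1\Psi_j$. Then $|Dv_j|^2\lesssim P_j$ and $\dot v_j=g+O(P_j)$. By \eqref{wave}, $\dot p+p=D\cdot q+|q|^2-p^2$, and so
$$
\dot g+g=D\cdot(q\,\partial_1\Psi_j)+O(P_j).
$$
We solve for $g$ by convolving with $e^{-\tau}\chi_{\{\tau>0\}}$. This is a contraction on $L^1$ and on $L^2$, and the factor $r/N$ in $D$ is increasing in $\tau$. Hence $\dot v_j=D\cdot\tilde J+\tilde\nu$, with
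$$
\iint(|\tilde J|^2+|\tilde\nu|)\,dx\,d\tau\lesssim\iint P_j\,dx\,d\tau.
$$
Since $dt=2(r/N)^2d\tau$, Theorem \ref{Th:trace} applies with $J=N\tilde J/(2r)$ and $\nu=N^2\tilde\nu/(2r^2)$. Together with Lemma \ref{Lem:wave} it gives
\begin{equation}\label{levels}
\sum_je^j|E(v_j)|\lesssim\sum_je^j\Big(|\{F\ge e^{j-1}\}|+\iint P_j\,dx\,d\tau\Big)\lesssim A.
\end{equation}

Suppose now that $\int_{B}F>\mu_V(B)$, where $B=B(x,r_0)$ and $r_0\le n/(2L)$. Let $r:=r_0(1-2/n)^{-1/2}$, $t=r^2/N$ and $|\eta|\le\sqrt t$. For each $y\in B$, one of the two numbers $|x\pm\eta-y|^2$ is at most $r_0^2+|\eta|^2\le(1-1/n)r^2$. Since $\binom{N/2}m\ge(n/2)^m/m!$, we get
$$
U(x+\eta,r)+U(x-\eta,r)\gtrsim\frac1{|B|}\int_BF>\frac{\mu_V(B)}{|B|}.
$$
On the other hand,
$$
V(x)-8\le h(x\pm\eta,t)\le8+\sup_z\big\{V(z)-4|z-x|^2/t\big\}.
$$
The supremum is attained at a point with $|z-x|\le Lt/4\le r_0/2$, and $4/t\ge2n/r_0^2$. By \eqref{cap}, $e^{h(x\pm\eta,t)}\lesssim\mu_V(B)/|B|$.

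Therefore $R\ge-C$ at one of the points $(x\pm\eta,t)$. At that point $Z=e^he^R/\cosh R\ge ce^{V(x)}$, with $c>0$ absolute. If $e^j\le ce^{V(x)}<e^{j+1}$, we conclude that $x\in E(v_j)$. The proposition follows from \eqref{levels}.
\end{proof}

\subsection{The global estimate}

Let $V$ now be any convex function. We disregard the null set of points $x$ where it is not differentiable. Define
$$
\varrho(y):=\sup\{s>0:V\le V(y)+1\text{ on }B(y,s)\}\in(0,\infty].
$$
We say that a triple $(x,y,r)$ with $|x-y|<r$ is
\begin{itemize}
\item \textit{of type 1} if $r\le\varrho(y)$;
\item \textit{of type 2} if $\varrho(y)<r\le n^4\varrho(y)$ and $r|\nabla V(x)|\le n^{3/4}$;
\item \textit{global} otherwise.
\end{itemize}

\begin{Lem}\label{Lem:glob}
Let $Q(x,y)$ be the supremum of $e^{V(x)}/\mu_V(B(x,r))$ over the $r$ for which $(x,y,r)$ is global, or $0$ if there is none. Then $\int Q(x,y)\,dx\lesssim1$ for every $y$.
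\end{Lem}

\begin{proof}
We may assume $\varrho(y)<\infty$ and normalize so that $y=0$, $V(0)=0$ and $\varrho(0)=1$. Write $B:=B(x,r)$. There is a unit vector $y'$ with $V(y')=1$, and any subgradient of $V$ at $y'$ has length at least $1$. If $\mathbf e$ is its direction, then $V(z)\ge z\cdot\mathbf e$ whenever $z\cdot\mathbf e\ge1$. We distinguish three cases.

$(a)$ Suppose that $1<r\le n^4$ and $r|\nabla V(x)|>n^{3/4}$. Apply \eqref{cap} with $z-x$ of length $r/\sqrt n$ in the direction of $\nabla V(x)$. This gives $\mu_V(B)\gtrsim e^{V(x)+n^{1/4}}|B|$. The contribution to the integral is at most a constant times
$$
e^{-n^{1/4}}\int_{|x|<n^4}\frac{dx}{|B(0,1\vee|x|)|}=e^{-n^{1/4}}(1+4n\log n)\lesssim1.
$$

$(b)$ Suppose that $r>n^4$ and $x\cdot\mathbf e+r\ge d:=\sqrt r$. If $V(x)\le d/4$, we use that $B$ contains a ball of radius $d/4$ on which $V\ge d/2$. If $V(x)>d/4$, then $r|\nabla V(x)|\ge x\cdot\nabla V(x)>d/4$. In this case $B$ contains a ball of radius $r/4$ on which $V\ge V(x)+d/8$. In both cases, since $d>n^2$ and $n$ is large,
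$$
\mu_V(B)\ge e^{V(x)+d/8}(4d)^{-n}|B|\ge re^{V(x)}|B|.
$$
As $r\ge n^4\vee|x|$, the contribution is at most $n^{-4}+n\int_{n^4}^\infty s^{-2}ds\lesssim1$.

$(c)$ Suppose that $r>n^4$ and $x\cdot\mathbf e+r<\sqrt r$. Then $|x|>n^4/2$, and the angle $\omega$ between $x$ and $-\mathbf e$ satisfies $\cos\omega\ge1-|x|^{-1/2}$. A spherical cap of angular radius $\omega\le\pi/2$ has normalized measure at most $\sin^{n-1}\omega$. By Jensen's inequality, $\mu_V(B)\ge e^{V(x)}|B|$. So the contribution is at most
$$
n\int_{n^4/2}^\infty(2s^{-1/2})^{(n-1)/2}\frac{ds}s\lesssim1.\qedhere
$$
\end{proof}

\subsection{End of the proof}

$(a)$ Put $F:=|f|e^V$. Restricting the integral in the definition of $\CM_V$ to each kind of triple, we obtain
$$
\CM_Vf\le\CM_1f+\CM_2f+\CM_{glob}f.
$$
By homogeneity it is enough to estimate the sets where these functions exceed $1$. Lemma \ref{Lem:glob} gives $\|\CM_{glob}f\|_{L^1(\mu_V)}\lesssim\int F$.

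For a triple of type 1 we have $|V(x)-V(y)|\le1$, because $V(x)\ge2V(y)-V(2y-x)$. Suppose that $j\le V(x)<j+1$ and $\CM_1f(x)>1$. Then $e^{-j}F\chi_{\{j-1\le V\le j+2\}}$ has Lebesgue mean greater than $1$ on some ball centered at $x$. Proposition \ref{Prop:loc} for the zero potential, with $L\to0$, gives
$$
\mu_V(\{\CM_1f>1\})\lesssim\sum_{j\in\mathbb Z}\int_{\{j-1\le V\le j+2\}}F\lesssim\int F.
$$

For type 2, let $\Delta_k:=[n^{k/8},n^{(k+1)/8})$ and $L_k:=\frac12n^{1-(k+1)/8}$, $k\in\mathbb Z$. Let $F_k$ be the restriction of $F$ to the set of $y$ such that $(\varrho(y),n^4\varrho(y)]$ meets $\Delta_k$. Then $\sum_kF_k\le34F$. Let $V_k$ be the supremum of the affine minorants of $V$ with slope at most $L_k$; the indices $k$ for which there is none are omitted. The function $V_k$ is convex and $L_k$-Lipschitz, and $V_k\le V$.

If $\CM_2f(x)>1$, there are $k$ and $r\in\Delta_k$ such that $|\nabla V(x)|\le n^{3/4}/r\le L_k$ and
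$$
\int_{B(x,r)}F_k>\mu_V(B(x,r))\ge\mu_{V_k}(B(x,r)).
$$
At such a point $V_k(x)=V(x)$, and $r\le n/(2L_k)$. Proposition \ref{Prop:loc}, applied to each pair $(V_k,F_k)$, gives $\mu_V(\{\CM_2f>1\})\lesssim\sum_k\int F_k\lesssim\int F$. This proves $(a)$.

$(b)$ This follows from $(a)$ by Marcinkiewicz interpolation.

$(c)$ We use a standard change of density. Let $g(x):=\|f(x,\cdot)\|_X$ and $O:=\{\CM_Vg>1\}$, so that $\mu_V(O)\lesssim\int g\,d\mu_V$. The sublinear operator $\varphi\mapsto\chi_{O^c}\CM_V(\varphi g)$ is a contraction from $L^\infty(g\,d\mu_V)$ into $L^\infty(\mu_V)$. By $(a)$, it maps $L^1(g\,d\mu_V)$ into $L^{1,\infty}(\mu_V)$. Interpolation gives
$$
\int_{O^c}\CM_V(\varphi g)^q\,d\mu_V\le C_q\int|\varphi|^qg\,d\mu_V.
$$
Take $\varphi=f(\cdot,w)/g$ and integrate in $w$. We get $\int_{O^c}\|\CM_Vf\|_X^q\,d\mu_V\le C_q\int g\,d\mu_V$. Chebyshev's inequality and homogeneity finish the proof. \qed

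\section{Proof of Theorem \ref{Th:prod}}

Theorem \ref{Th:main} gives $(a)\Rightarrow(b)$. Since $\mathfrak c(V)\ge1$ for every $V$, $(b)\Rightarrow(c)$.

$(c)\Rightarrow(a)$ Suppose that $\phi$ is not convex. After a translation, $\phi''(0)<0$. Choose $\lambda>0$ so small that $w:=e^{\lambda\phi}$ satisfies $w''(0)<0$. The function $(x,y)\mapsto w(x+y)/w(x)$ equals $1$ at the origin and has negative Laplacian there. Its logarithm grows at most quadratically. Hence $W_t(W_tw/w)(0)<1$ for some small $t>0$. By Jensen's inequality,
$$
a:=W_t(\log w)(0)=W_t(\log W_tw)(0)+3\delta\quad\text{with }\delta>0.
$$

Let $r:=\sqrt{nt}$, $B:=B(0,r)$ and $V:=V_{n,\lambda}$. A uniform point $x\in B$ can be written as a Gaussian vector of covariance $t\,\mathrm{Id}$ times a scalar that tends to $1$ in probability. Thus $\frac1n\sum_i g(x_i)\to W_tg(0)$ in probability, for every continuous $g$ of at most quadratic growth. We apply this to $\log w$ and $\log W_tw$. For $n$ large, on a subset of $B$ of measure at least $|B|/2$,
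$$
e^{V(x)}\ge e^{n(a-\delta)}\quad\text{and}\quad\prod_iW_tw(x_i)\le e^{n(a-2\delta)}.
$$
By Stirling's formula, $\chi_{B(0,r+r/n)}\lesssim\sqrt n\,|B|\,W_t$ in $\Rn$. So, on the same subset,
$$
\mu_V(B(x,r+r/n))\lesssim\sqrt n\,|B|\,e^{n(a-2\delta)}.
$$
Testing $\CM_V$ on $\chi_{B(0,r/n)}$ gives $\mathfrak c(V)\gtrsim n^{-1/2}e^{n\delta}$, which contradicts $(c)$. \qed

\end{document}
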